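\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{ques}[prop]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Dec}{\mathrm{Cup}}
\newcommand{\eu}{\mathrm{eu}}

\newenvironment{prv}{\noindent Proof:}{$\Box$\medskip}

\begin{document}

\title{Left-orderable arithmetic complex hyperbolic lattices}
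\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma<SU(n,1)$ be an arithmetic lattice defined by a hermitian form over a CM extension $E/F$. Assume that, for $p=2$ or for $p=3$, all primes of $F$ above $p$ split in $E$. We prove that $\Gamma$ is virtually residually rationally solvable, hence virtually locally indicable and virtually left-orderable. This gives uniform and non uniform left-orderable lattices in $SU(n,1)$ for every $n$. The method is to write the Bockstein of a congruence character as a sum of cup products of integral classes of degree one. We also treat real hyperbolic lattices of quaternionic type.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

The rational derived series of a group $\Gamma$ is defined by $\Gamma^{(0)}=\Gamma$ and $\Gamma^{(j+1)}=\ker(\Gamma^{(j)}\to H_1(\Gamma^{(j)},\Q))$. The problem of deciding which arithmetic groups act faithfully on the real line \cite{Mor} brings in the following properties of a countable group:

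\begin{enumerate}
\item $LO$: $\Gamma$ has a left invariant total order. Equivalently, it acts faithfully on $\R$ by orientation preserving homeomorphisms.
\item $LI$: $\Gamma$ is locally indicable, that is, each of its non trivial finitely generated subgroups maps onto $\Z$.
\item $RS$: $\Gamma$ is residually rationally solvable, that is, $\bigcap_j\Gamma^{(j)}=\{1\}$.
\item $RFRS$: there are finite index subgroups $\Gamma=\Gamma_0>\Gamma_1>\cdots$ with trivial intersection such that $\Gamma_j^{(1)}<\Gamma_{j+1}$ \cite{Ag1}.
\end{enumerate}

They pass to subgroups and
$$RFRS\Rightarrow RS\Rightarrow LI\Rightarrow LO.$$
The first two implications follow from the definitions and the third is a theorem of Burns and Hale \cite{BH}.

\subsection{}

By Deroin and Hurtado \cite{DH}, an irreducible lattice in a semisimple Lie group with finite center and real rank $\ge2$ is never left-orderable. So the problem is now about rank one. Lattices in $SO(3,1)$ \cite{Ag2,Wis} and arithmetic lattices in $SO(n,1)$ defined by quadratic forms \cite{BHW} virtually embed in right-angled Artin groups, and are therefore virtually $RFRS$ \cite{Ag1}.

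This route is closed for $SU(n,1)$, $n\ge2$. Uniform lattices admit no such embedding \cite{Py}, and non uniform ones are not even virtually $RFRS$, because of their cusp groups. Agol and Stover \cite{AS} found a uniform $RFRS$ lattice in $PU(2,1)$, in a Deligne--Mostow commensurability class. We know of no left-orderable example in the literature with $n\ge3$, and of no non uniform one with $n\ge 2$.

\subsection{}

Let $F$ be a totally real number field, $E/F$ a totally imaginary quadratic extension and $(V,h)$ a hermitian space over $E$, of signature $(n,1)$ at one real place of $F$ and positive definite at the others. A {\em lattice of the simplest type over $E$} is a subgroup of $SU(n,1)$ commensurable with the stabilizer in $SU(V,h)$ of an $\cO_E$-lattice, for some such $(V,h)$. Consider the condition:
$$\text{for some } p\in\{2,3\},\text{ every prime of } F \text{ above } p \text{ splits in } E. \leqno{(*)}$$

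\begin{theo}\label{main}
If $E$ satisfies $(*)$, every lattice of the simplest type over $E$ has a finite index subgroup satisfying $RS$. This subgroup is locally indicable and left-orderable.
\end{theo}

Every $F$ has infinitely many extensions $E$ satisfying $(*)$. For $n\ge2$ the lattice is non uniform exactly when $F=\Q$. Hence:

\begin{coro}
For every $n\ge2$, $SU(n,1)$ contains infinitely many commensurability classes of uniform lattices, and infinitely many of non uniform lattices, with a left-orderable member. In particular, for squarefree $d>0$, the Picard modular group $SU(n,1;\cO_{\Q(\sqrt{-d})})$ is virtually left-orderable if $d\equiv2 \bmod 3$ or $d\equiv7\bmod 8$.
\end{coro}

For $n$ odd, $SO(n,1)$ has a second family of arithmetic lattices, defined by skew-hermitian forms over a totally indefinite quaternion algebra $D$ over $F$. They are not covered by \cite{BHW}.

\begin{theo}\label{real}
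If $D$ is unramified at all primes above $2$, or at all primes above $3$, these lattices virtually satisfy $RS$. Hence they are virtually left-orderable.
\end{theo}

We do not know whether $(*)$ can be removed.

\subsection{}

Here is the plan of the proof. A group acting on an abelian scheme and preserving a line bundle of index $i$ acquires cohomology classes of degree $i$, with coefficients in the base ring. We apply this to $\Lambda_F\otimes_{\cO_F}B$, where $\Lambda_F\subset V$ is a lattice and $B$ is the universal abelian scheme over a Hilbert modular scheme. The index is $2$, and we get a family of classes in degree $2$.

At a point with complex multiplication by $E$, these classes are sums of cup products of classes of degree $1$. Under $(*)$ the prime-to-$p$ Hecke translates of such a point are Zariski dense modulo $p$. So all classes in the family are sums of cup products, with no denominator at $p$. On the other hand, at a supersingular point with an extra automorphism, one of them is a multiple of the Bockstein of a congruence character $\chi$. It follows that $\chi$ vanishes on the second rational derived subgroup. The translates of $\chi$ under the commensurator then push the rational derived series down a congruence tower.

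\subsection{}

The last step adapts the argument of \cite{AS}, where a congruence quotient has to factor through the free abelianization. Classes of degree $1$ on lattices of the simplest type were first obtained from the Weil representation by Kazhdan \cite{Kaz}. With rational coefficients, the relation between their cup products and the classes of Kudla and Millson \cite{KM} is studied in \cite{BMM}, and Stover and Toledo \cite{ST} applied it to central extensions. These results do not see torsion, and we do not use them.

Producing integral classes of arithmetic groups from the equivariant coherent cohomology of abelian schemes is an idea of Kings and Sprang \cite{KS}, who work with the Poincar\'e bundle. The density of Hecke orbits is Chai's theorem \cite{Cha}, and Hida \cite{Hid} used density of CM points to test Hilbert modular forms modulo $p$. The embedding that gives Theorem \ref{real} goes back to \cite{RV}.

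\section{Theta classes}

\subsection{Cup products and characters}

Let $p$ be a prime. For a group $\Gamma$, let $\Dec(\Gamma)\subset H^2(\Gamma,\Z_p)$ be the submodule generated by the products of two classes in $H^1(\Gamma,\Z_p)$. It is preserved by restriction to subgroups. Let $\beta:\Hom(\Gamma,\F_p)\to H^2(\Gamma,\Z_p)$ be the connecting map of $0\to\Z_p\to\Z_p\to\F_p\to0$. Its image is the $p$-torsion $H^2(\Gamma,\Z_p)[p]$.

\begin{lem}\label{detect}
If $\beta(\chi)\in\Dec(\Gamma)$, then $\chi$ vanishes on $\Gamma^{(2)}$.
\end{lem}
\begin{prv}
Homomorphisms to $\Z_p$ vanish on $\Gamma^{(1)}$, so $\beta(\chi|_{\Gamma^{(1)}})=0$. Hence $\chi|_{\Gamma^{(1)}}$ lifts to a homomorphism $\Gamma^{(1)}\to\Z_p$, which vanishes on $\Gamma^{(2)}$.
\end{prv}

An arithmetic group $\Gamma$ is of type $FP_\infty$ \cite{BS}. So $H^i(\Gamma,\Z_p)$ is finitely generated, and $H^i(\Gamma,R)=H^i(\Gamma,\Z_p)\otimes R$ for every flat $\Z_p$-algebra $R$.

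\subsection{Definition of the classes}

Let $A$ be an abelian scheme over a noetherian domain $R$ of characteristic $0$. Line bundles on $A$ will always be rigidified along the zero section. Let $L$ be a non degenerate line bundle and $i$ its index \cite[\S16]{Mum}. On a complex fibre, $i$ is the number of negative eigenvalues of the hermitian form of $L$. Then $H^j(A,L)=0$ for $j\ne i$, and $H^i(A,L)$ is a finite projective $R$-module whose formation commutes with base change. Pull-back by an isogeny is injective on it.

Let a group $\Gamma$ act on $A$ by $R$-group automorphisms preserving the isomorphism class of $L$. Rigidified bundles have no automorphisms, so $L$ is canonically $\Gamma$-equivariant. Consider its equivariant cohomology \cite[Ch. V]{Gro}. The spectral sequence $H^a(\Gamma,H^b(A,L))\Rightarrow H^{a+b}_\Gamma(A,L)$ gives $H^i_\Gamma(A,L)=H^i(A,L)^\Gamma$.

\begin{defi}
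We denote by $\theta$ the pull-back along the zero section:
$$\theta:H^i(A,L)^\Gamma=H^i_\Gamma(A,L)\longrightarrow H^i_\Gamma(\mathrm{Spec}\,R,\cO)=H^i(\Gamma,R).$$
\end{defi}

The map $\theta$ is $R$-linear, and $\theta(\xi)=\xi(0)$ if $i=0$. Pull-backs and products in equivariant cohomology give the following two properties.

\begin{itemize}
\item[($\theta1$)] $\theta$ commutes with base change. If $\varphi:\Gamma'\to\Gamma$ is a homomorphism and $f:A'\to A$ is a $\varphi$-equivariant isogeny, then $\theta(f^*\xi)=\varphi^*\theta(\xi)$.
\item[($\theta2$)] On a product $(A_1\times A_2,L_1\boxtimes L_2)$ with the diagonal action, invariant classes $\xi_1,\xi_2$ satisfy $\theta(\xi_1\boxtimes\xi_2)=\theta(\xi_1)\cup\theta(\xi_2)$.
\end{itemize}

Say a group is $FAb$ if its finite index subgroups have finite abelianization. By Margulis' normal subgroup theorem \cite{Mar}, this holds for $S$-arithmetic subgroups of absolutely almost simple groups of $S$-rank $\ge2$.

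\begin{lem}\label{finite}
Let $k$ be algebraically closed of characteristic $0$ and $Y$ a finite dimensional $k$-vector space. Let $\mathcal G<GL(Y)$ be an irreducible subgroup containing the scalars, with $\mathcal G/k^*$ finite. A representation on $Y$ of an $FAb$ group which normalizes $\mathcal G$ has finite image. In particular, if $\Gamma$ is $FAb$, it acts on $H^i(A,L)$ through a finite group.
\end{lem}
\begin{prv}
The automorphisms of $\mathcal G$ fixing $k^*$ form a finite group. So a finite index subgroup centralizes $\mathcal G$. It acts by scalars, hence through a finite group. For the last assertion, pass to the geometric generic fibre. There $H^i(A,L)$ is an irreducible representation of the theta group of $L$, since it has weight one and dimension $\sqrt{\#K(L)}$ \cite[\S16, \S23]{Mum}.
\end{prv}

\subsection{Line bundles attached to quadratic forms}\label{quad}

Let $\mathfrak o$ be $\Z$ or $\cO_F$, and let $B$ be an abelian scheme with an action of $\mathfrak o$ and an $\mathfrak o$-linear polarization $\lambda$. Let $\Lambda$ be a finite projective $\mathfrak o$-module with a quadratic form $q:\Lambda\to\mathfrak o$. Choose a bilinear form $b$ with $b(x,x)=q(x)$. It gives a homomorphism
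$$b\otimes\lambda:\Lambda\otimes_{\mathfrak o}B\to\Lambda^\vee\otimes_{\mathfrak o}B^\vee=(\Lambda\otimes_{\mathfrak o}B)^\vee .$$
We put $L_q=(1,b\otimes\lambda)^*\cP$, where $\cP$ is the Poincar\'e bundle. This does not depend on $b$: an alternating form can be written $b'-{}^tb'$, and $(1,f)^*\cP\simeq(1,f^\vee)^*\cP$ for every $f:A\to A^\vee$.

Thus $L_q$ is symmetric, additive in $q$, functorial in $\Lambda$, and invariant under $O(\Lambda,q)$. Its Riemann form is the tensor product of $b+{}^tb$ with that of $\lambda$. If $\mathfrak o=\Z$ and $B$ is an elliptic curve, we take for $\lambda$ the principal polarization. A form of signature $(j,i)$ then gives a bundle of index $i$.

\section{Two lattices in a hermitian space}\label{setup}

\subsection{}

Fix $p$ as in $(*)$. Put $r=4$ if $p=2$, $r=3$ if $p=3$, and $\kappa=2r$. Let $W$ be the ring of Witt vectors of $\overline\F_p$, and fix an embedding $W\subset\C$.

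Since $RS$ passes to subgroups, we may add totally positive lines to $V$. So we assume that $m=\dim_EV=n+1$ is {\em at least $4$ and prime to $p$}. Let $G=SU(V,h)$, an algebraic group over $F$.

Let $\mathfrak d$ be the different of $F$. Choose a totally positive $c\in\mathfrak d^{-1}$ which generates $\mathfrak d^{-1}\otimes\Z_p$, and put
$$q(x)=h(x,x),\qquad Q=\mathrm{Tr}_{F/\Q}(c\,q).$$
The rational quadratic space $(V,Q)$ has dimension $\ge8$ and exactly $2$ negative squares. By Meyer's theorem its Witt index is $2$. Write $\Spin$ for its spin group. As $\mathrm{Res}_{F/\Q}G$ is simply connected, its map to $SO(V,Q)$ lifts uniquely to $\Spin$. We use such lifts, also for special linear groups, without further mention.

\subsection{Local lattices}

By $(*)$, for each $w\mid p$ we have $V\otimes_FF_w=X_w\oplus X_w^*$, with $X_w=F_w^m$, $q(x,\varphi)=\varphi(x)$ and $G(F_w)=SL(X_w)$. Let $M_w=\cO_w^m$ and let $M_w^*\subset X_w^*$ be the dual lattice. Denote by $X,X^*,M,M^*$ the direct sums over $w\mid p$. The form $Q$ identifies $M^*$ with the $\Z_p$-dual of $M$.

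Fix one prime $v\mid p$, and let $e_1,\dots,e_m$ be the standard basis of $X_v$. Let $x_{12}(b)\in SL_m(F_v)$ be the elementary matrix $e_2\mapsto e_2+be_1$. Put
$$P=\{g\in SL_m(\cO_v):g\equiv1\bmod\kappa\},\qquad t=x_{12}(\kappa)\in P.$$

Choose a $\Z_p$-basis $(o_l)$ of $\cO_v$ containing $1$. Complete the vectors $o_le_j$ to a $\Z_p$-basis $(f_i)$ of $M$, numbered so that $f_1=e_1$ and $f_2=e_2$. Put $g_2=\kappa^{-1}f_2$ and $g_i=f_i$ for $i\neq2$, and let $(g_i^*)$ be the dual basis of $X^*$. Define
$$\Lambda_p=\langle g_1,g_2,g_1^*,g_2^*\rangle_{\Z_p}\ \perp\ \langle g_i,\kappa g_i^*:i\ge3\rangle_{\Z_p}.$$
Note that
\begin{equation}\label{sandwich}
\Lambda_p=N\oplus N',\qquad M\subset N\subset\kappa^{-1}M,\qquad\kappa M^*\subset N'\subset M^*.
\end{equation}
Let $K_p$ be the stabilizer of $\Lambda_p$ in $\Spin(\Q_p)$. Let $y_{ij}(a)\in\Spin(\Q_p)$ be the image of the elementary automorphism $g_j\mapsto g_j+ag_i$ of the $\Q_p$-vector space $X$. Then $y_{i2}(1)$ and $y_{2i}(\kappa)$ lie in $K_p$ for $i\ge3$, and
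\begin{equation}\label{tprod}
t=y_{12}(1)\prod y_{ij}(\kappa).
\end{equation}
The product is over the pairs $(f_i,f_j)=(o_le_1,o_le_2)$ with $o_l\ne1$, so that $i,j\ge3$.

\subsection{Global lattices}

Let $U=\Z^2\oplus(\Z^2)^*$, with the form $(x,\varphi)\mapsto\varphi(x)$ and the natural action of $SL_2(\Z)$.

\begin{lem}\label{lattice}
There is a $\Z$-lattice $\Lambda=U\perp\Lambda_0$ in $(V,Q)$ with the following properties:
\begin{itemize}
\item $\Lambda\otimes\Z_p=\Lambda_p$;
\item $\Lambda_0$ is positive definite and $Q(\Lambda_0)\subset\kappa\Z$;
\item the standard basis of $U$ is $k\cdot(g_1,g_2,g_1^*,g_2^*)$ for some $k\in K_p$.
\end{itemize}
\end{lem}
\begin{prv}
The Witt index being $2$, $V$ contains a copy of $U$. By Witt's theorem its basis is the image of $(g_1,g_2,g_1^*,g_2^*)$ under an isometry of $V\otimes\Q_p$. The orthogonal complement contains a hyperbolic plane over $\Q_p$, so we may take this isometry to come from $\Spin(\Q_p)=\Spin(\Q)K_p$. After moving $U$ by an element of $\Spin(\Q)$, it lies in $K_p$. Now take any lattice in $U^\perp$ whose completion at $p$ is the complement of $U\otimes\Z_p$ in $\Lambda_p$, and multiply it by a suitable integer prime to $p$.
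\end{prv}

Choose also an $\cO_E$-lattice $\Lambda_F\subset V$ with $\Lambda_F\otimes\Z_p=M\oplus\kappa M^*$. Multiplying it by an integer prime to $p$, we arrange that
$$\Lambda_F\subset\Lambda,\qquad q(\Lambda_F)\subset2\cO_F.$$

Let $\Delta_0<G(F)$ consist of the elements which preserve $\Lambda\otimes\Z_\ell$ and $\Lambda_F\otimes\Z_\ell$ for all $\ell\ne p$, and which lie in the principal congruence subgroup of level $\kappa$ of $SL_m(\cO_w)$ for all $w\mid p$, $w\ne v$. No condition is imposed at $v$. So $\Delta_0$ is $S$-arithmetic of rank $\ge 2$, hence $FAb$.

{\em The letter $\Delta$ will always denote a finite index subgroup of $\Delta_0$}, and we put $\Delta_P=\Delta\cap P$. This is an arithmetic lattice in $SU(n,1)$. It preserves $\Lambda_F$ and, by (\ref{sandwich}), $\Lambda$.

\begin{lem}\label{dense}
The closure of $\Delta$ in $G(\A_{F,f})$ is open and contains $G(F_v)$.
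\end{lem}
\begin{prv}
For $\Delta_0$ this is strong approximation. The general case follows because $SL_m(F_v)$ has no proper subgroup of finite index.
\end{prv}

The next two sections prepare the proof of the following statement.

\begin{theo}\label{key}
There are a subgroup $\Delta$ and a continuous homomorphism $\chi:P\to\F_p$ such that $\chi(t)\ne0$ and $\beta(\chi|_{\Delta_P})\in\Dec(\Delta_P)$.
\end{theo}

\section{A torsion class at a supersingular point}

\subsection{An Euler class for formal groups}

Let $C<SL_2(\Z)$ be cyclic of order $r$. Fix an isomorphism $H^2(C,\Z)=\Z/r$, so that $H^2(C,R)=R/r$ for every ring $R$.

Let $\mathfrak F$ be a one dimensional commutative formal group law over a noetherian ring $R$, and let $\hat\cO=R[[z_1,z_2]]$ be the ring of the formal group $\Z^2\otimes\mathfrak F$. The module $\Ext^j_{\hat\cO}(R,\hat\cO)$ vanishes for $j\neq2$. For $j=2$ it is $\det\Lie(\Z^2\otimes\mathfrak F)=\Lie(\mathfrak F)^{\otimes2}$, on which $C$ acts trivially. Define $\eu$ as the composite
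$$\Lie(\mathfrak F)^{\otimes2}=\Ext^2_{\hat\cO\rtimes C}(R,\hat\cO)\to\Ext^2_{\hat\cO\rtimes C}(R,R)\to\Ext^2_{R[C]}(R,R)=R/r.$$
It is $R$-linear and invariant under isomorphisms of formal groups. It commutes with base change, because a resolution of $R$ by finite free $\hat\cO\rtimes C$-modules remains one after base change.

\begin{lem}\label{euler}
Let $\mathfrak F$ be the formal group of a Weierstrass equation with coefficients $a_1,a_2,a_3,a_4,a_6$, in the parameter $z=-x/y$. Let $\partial=d/dz\in\Lie(\mathfrak F)$. Then
$$\eu(\partial^{\otimes2})=\pm b_2\bmod r,\qquad\text{where } b_2=a_1^2+4a_2.$$
\end{lem}
\begin{prv}
Consider first $\hat{\mathbb G}_m$ over $\Z$, with its coordinate $T$. Here $\hat\cO$ is the completion of the group ring $\Z[Y]$ of a lattice $Y\simeq\Z^2$, on which $C$ acts by rotations. Completion is flat, so $\eu$ is the composite
$$H^2(Y\rtimes C,\Z[Y])\to H^2(Y\rtimes C,\Z)\to H^2(C,\Z).$$
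The first group is the $C$-equivariant cohomology with compact supports of the plane $Y_\R$, and is generated by the Thom class. The first map sends it to the equivariant class of the origin in the torus $Y_\R/Y$. The second map is restriction to the origin. The result is the Euler class of a faithful rotation representation of $C$, a generator of $\Z/r$. Hence $\eu((T\,d/dT)^{\otimes2})=\epsilon\in\{\pm1\}$.

Now take $R=\Z[a_1,a_2,a_3,a_4,a_6]$. The map $z\mapsto uz$ is an isomorphism from the formal group with coefficients $u^ia_i$ to the one with coefficients $a_i$. So $\eu(\partial^{\otimes2})\in R/r$ is homogeneous of weight $2$ when $a_i$ has weight $i$. In particular it involves only $a_1$ and $a_2$.

Specialize to the nodal cubic $(y-s_1x)(y-s_2x)=x^3$ over $\Z[s_1,s_2,(s_1-s_2)^{-1}]$. The function $T=(1+s_1z)/(1+s_2z)$ identifies its formal group with $\hat{\mathbb G}_m$, and takes $\partial$ to $(s_1-s_2)\,T\,d/dT$. So $\eu(\partial^{\otimes2})$ specializes to $\epsilon(s_1-s_2)^2=\epsilon b_2$. This specialization is injective on $(\Z/r)[a_1,a_2]$, which proves the lemma.
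\end{prv}

\subsection{The Poincar\'e bundle}

Take an elliptic curve with $j=1728$ if $p=2$, and with $j=0$ if $p=3$. Over the ring of integers $R$ of some finite extension of $W[1/p]$, it has a smooth Weierstrass model $\cE$ and an automorphism $\zeta$ of order $r$. The latter acts on $\Lie(\cE)$ by a primitive $r$-th root of unity, also written $\zeta$. From now on $R$ denotes this ring.

\begin{lem}\label{btwo}
The coefficient $b_2$ of $\cE$ is not in $rR$.
\end{lem}
\begin{prv}
Suppose it is. The discriminant $-b_2^2b_8-8b_4^3-27b_6^2+9b_2b_4b_6$ is a unit. If $p=3$, the relation $c_4=b_2^2-24b_4=0$ gives $b_4\in3R$. If $p=2$, the relation $c_6=-b_2^3+36b_2b_4-216b_6=0$ gives $b_6\in2R$. In both cases the discriminant lies in $pR$, a contradiction.
\end{prv}

Put $A=\Z^2\otimes\cE$. Then $U\otimes\cE=A\times A^\vee$, and the bundle attached to the form of $U$ is $\cP$.

\begin{lem}\label{poincare}
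The $R$-module $H^2(A\times A^\vee,\cP)$ is free of rank one. The group $SL_2(\Z)$ acts trivially on it and $\zeta$ acts by $\zeta^{\pm2}$. A generator $\xi_U$ satisfies $\theta(\xi_U)\ne0$ in $H^2(C,R)$.
\end{lem}
\begin{prv}
Let $\pi:A\times A^\vee\to A$ be the projection and $e$ the zero section of $A$. One knows that $R\pi_*\cP=e_*\mathcal L[-2]$ for an invertible $R$-module $\mathcal L$, see \cite[\S13]{Mum} and \cite[\S1]{Lau}. Thus $\mathcal L=H^2(A\times A^\vee,\cP)$. Restriction to $A\times\{0\}$, where $\cP$ is trivial, is a morphism $R\pi_*\cP\to\cO_A$, that is, an element
$$\rho\in\Ext^2_A(e_*\mathcal L,\cO_A)=\Hom_R(\mathcal L,\Lie(\cE)^{\otimes2}).$$
Over the residue field, the derived fibre of this morphism at the origin is the evaluation $R\Gamma(A^\vee_{\overline\F_p},\cO)\to\overline\F_p$, which is not zero. So $\rho$ is an isomorphism. It is equivariant under $SL_2(\Z)$ and $\zeta$, which gives the first two assertions.

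The zero section of $A\times A^\vee$ factors through $A\times\{0\}$. Hence $\theta(\xi_U)$ is obtained by applying $R\Gamma$ to the $C$-equivariant composite
$$e_*R\xrightarrow{\rho(\xi_U)}\cO_A[2]\longrightarrow e_*R[2].$$
This composite can be computed on the completion of $A$ along $e$, so $\theta(\xi_U)=\pm\eu(\rho(\xi_U))$. Lemmas \ref{euler} and \ref{btwo} show that it is not zero.
\end{prv}

\subsection{A character of the spin group}

Let $\tilde\Gamma$ be the stabilizer of $\Lambda$ in $\Spin(\Q)$. The bundle $L_Q$ on $\Lambda\otimes\cE$ has index $2$. Let $\Gamma_*$ be the kernel of the action of $\tilde\Gamma$ on $H^2(\Lambda\otimes\cE,L_Q)$. It has finite index by Lemma \ref{finite}.

The congruence kernel of $\Spin$ is trivial. Indeed it is central because the $\Q$-rank is $2$ \cite{Rag}, and the metaplectic kernel vanishes because $\Spin(\R)$ is not simply connected \cite{PR}. By strong approximation, the profinite completion of $\tilde\Gamma$ is therefore the stabilizer $K$ of $\Lambda\otimes\hat\Z$ in $\Spin(\A_f)$. The closure $K_*$ of $\Gamma_*$ is open and normal in $K$, and every homomorphism $\Gamma_*\to\F_p$ extends continuously to $K_*$. We view $K_p$ as a direct factor of $K$.

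\begin{prop}\label{torsion}
The element $t$ lies in $K_*$. There is $\xi\in H^2(\Lambda\otimes\cE,L_Q)$ such that
$$\theta(\xi)=\sum_i\beta(\chi_i)\otimes c_i\in H^2(\Gamma_*,\Z_p)\otimes R,$$
where $\chi_i\in\Hom(\Gamma_*,\F_p)$, the $c_i$ are $\F_p$-linearly independent in $R/p$, and $\chi_1(t)\ne0$.
\end{prop}
\begin{prv}
Write $Q|_{\Lambda_0}=2rQ_0$. The bundle $L_{Q_0}$ on $\Lambda_0\otimes\cE$ is ample, so its square has no base point on the special fibre \cite[\S6]{Mum}. Sections lift to $R$, so $L_{Q_0}^2$ has a section $s$ with $s(0)\in R^*$. Then $\xi_0=\prod_{j=0}^{r-1}(\zeta^j)^*s$ is a $\zeta$-invariant section of $L_{Q_0}^{2r}$ with $\xi_0(0)\in R^*$. By the K\"unneth formula,
$$H^2(\Lambda\otimes\cE,L_Q)=R\,\xi_U\otimes H^0(\Lambda_0\otimes\cE,L_{Q_0}^{2r}).$$
In particular $SL_2(\Z)$, acting on $U$, maps into $\Gamma_*$. Put $\xi=\xi_U\boxtimes\xi_0$.

The automorphism $\zeta$ commutes with $\Gamma_*$, so ($\theta1$) gives $\theta(\xi)=\theta(\zeta^*\xi)=\zeta^{\pm2}\theta(\xi)$. Since $\zeta^2-1$ divides $p$, the class $\theta(\xi)$ is killed by $p$. As $R$ is flat over $\Z_p$, it lies in $H^2(\Gamma_*,\Z_p)[p]\otimes_{\F_p}R/p$. So it has the required shape.

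By ($\theta2$) and Lemma \ref{poincare}, the restriction of $\theta(\xi)$ to $C$ is $\xi_0(0)\theta(\xi_U)\ne0$. So one of the characters, say $\chi_1$, is non trivial on $SL_2(\Z)$. It is then non zero on $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, which normally generates $SL_2(\Z)$. This matrix topologically generates a copy of $\hat\Z$ in $K_*$, and $\chi_1$ factors there through $\Z_p$. With $k$ as in Lemma \ref{lattice}, we get $k\,y_{12}(1)k^{-1}\in K_*$ and
$$\chi_1(k\,y_{12}(1)k^{-1})\ne0.$$
By normality $y_{12}(1)\in K_*$, and in the same way $y_{21}(1)\in K_*$.

Choose $\gamma\in\tilde\Gamma\cap kK_*$ and replace $\xi$ by $\gamma^*\xi$. By ($\theta1$) this replaces $\chi_i$ by $x\mapsto\chi_i(\gamma x\gamma^{-1})=\chi_i(kxk^{-1})$. We now have $\chi_1(y_{12}(1))\ne0$.

Let $i,j\ge3$ be distinct. Since $K_*$ is normal in $K$, it contains
$$y_{i1}(1)=[y_{i2}(1),y_{21}(1)]\quad\text{and}\quad y_{1j}(\kappa)=[y_{12}(1),y_{2j}(\kappa)].$$
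Their commutator $y_{ij}(\kappa)$ lies in $\ker\chi_1$. By (\ref{tprod}), $t\in K_*$ and $\chi_1(t)=\chi_1(y_{12}(1))\ne0$.
\end{prv}

\section{Cup products along a Hecke orbit}

\subsection{The Hilbert modular family}

\begin{prop}\label{family}
There is a smooth integral affine $W$-scheme $S$ with integral special fibre, an abelian scheme $B/S$ of relative dimension $[F:\Q]$ with an action of $\cO_F$, and an $\cO_F$-linear polarization $\lambda$ of degree prime to $p$, such that:
\begin{enumerate}
\item for some $z\in S(R)$, $B_z$ is $\cO_F\otimes\cE$, polarized by the form $\mathrm{Tr}_{F/\Q}(cxy)$;
\item there is a set $\Sigma\subset S(W)$, whose reduction is Zariski dense in the special fibre, such that for $y\in\Sigma$ the action of $\cO_F$ extends to an embedding $\cO_E\to\mathrm{End}(B_y)\otimes\Z_{(p)}$.
\end{enumerate}
\end{prop}
\begin{prv}
Let $\mathcal M/W$ be the moduli scheme of abelian schemes with an action of $\cO_F$ whose Lie algebra is locally free of rank one over $\cO_F\otimes\cO$, with polarization module $\mathfrak d^{-1}$ and a $\mu_5$-level structure. It is a fine moduli scheme, smooth with geometrically irreducible fibres \cite{Rap,DP}. The element $c$ defines a polarization of degree prime to $p$ on the universal object. The abelian scheme $\cO_F\otimes\cE$, with any level structure, gives $z\in\mathcal M(R)$. Let $S$ be an affine neighbourhood of the image of $z$.

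By $(*)$ we may choose one prime of $E$ above each $w\mid p$. The embeddings $E\to\overline\Q_p$ inducing the chosen primes form a CM type. An abelian variety with multiplication by $\cO_E$ of this type has ordinary reduction, by the Shimura--Taniyama formula. After an $\cO_F$-linear isogeny of degree prime to $p$, which adjusts the polarization module, the reduction defines a point $x\in\mathcal M(\overline\F_p)$.

Chai's theorem (\cite[\S5]{Cha}, see also \cite[\S6, \S9]{CO}) states that the prime-to-$p$ Hecke orbit of an ordinary point is Zariski dense in $\mathcal M_{\overline\F_p}$. The points in the orbit of $x$ are ordinary, and $\cO_F$-linearly isogenous to $x$ by isogenies of degree prime to $p$. Let $\Sigma$ consist of the Serre--Tate canonical lifts of those which lie in $S$. Endomorphisms lift to canonical lifts, so (2) holds.
\end{prv}

Put $\cA=\Lambda_F\otimes_{\cO_F}B$ and $L=L_q$, as in \ref{quad}. At $z$ we have $\cA_z=\Lambda_F\otimes_\Z\cE$, and $L$ is the pull-back of $L_Q$ by the isogeny
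\begin{equation}\label{iso}
f:\cA_z\to\Lambda\otimes\cE .
\end{equation}
In particular $L$ has index $2$.

\subsection{The fibres with complex multiplication}

Fix $y\in\Sigma$.

\begin{lem}\label{split}
There is an isogeny $A_1\times A_2\to\cA_y$ over $W$, equivariant for the stabilizer of $\Lambda_F$ in $G(F)$, which pulls $L$ back to $L_1\boxtimes L_2$ with both $L_i$ of index $1$. Let $\Omega_i=H_1(A_i(\C),\Z)$. Then:
\begin{enumerate}
\item the action on $\Omega_i\otimes\Q$ extends to an $F$-linear action of $G(F)$ preserving the complex structure and the Riemann form, and $\Delta_0$ preserves the completions of $\Omega_i$ away from $v$;
\item the completion of $\Omega_i\otimes\Q$ at $v$ is $X_v\oplus X_v^*$, with its natural action of $G(F_v)$, and that of $\Omega_i$ is $M_v\oplus\kappa M_v^*$. Both summands are isotropic for the Riemann form, which pairs $M_v$ and $M_v^*$ perfectly.
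\end{enumerate}
\end{lem}
\begin{prv}
The ring $\cO_E\otimes_{\cO_F}\cO_E\otimes\Z_{(p)}$ maps to $\mathrm{End}(\cA_y)\otimes\Z_{(p)}$, through $\Lambda_F$ and through $B_y$. As $E/F$ is unramified above $p$, it contains the two non trivial idempotents $\varepsilon_1,\varepsilon_2$ of $E\otimes_FE$. They commute with $G(F)$ on $H_1(\cA_y(\C),\Q)=V\otimes_FH_1(B_y(\C),\Q)$.

The commutant of $F$ in $\mathrm{End}(B_y)\otimes\Q$ is $E$, so the Rosati involution preserves $E$ and is complex conjugation on it. Hence adjunction for the Riemann form of $L$ acts on $E\otimes_FE$ by conjugating both factors, and fixes the $\varepsilon_i$. Their images on the generic fibre are therefore orthogonal abelian subvarieties. Let $A_1,A_2$ be their N\'eron models. The pull-back of $L$ is a box product on the generic fibre, hence over $W$. Assertion (1) is clear.

The Lie algebra of $\cA_y(\C)$ is the sum over the real places $\sigma$ of $F$ of the spaces $V_\sigma\otimes_\R\C=V_\sigma\oplus\overline{V_\sigma}$, where $V_\sigma=V\otimes_{F,\sigma}\R$. The $\varepsilon_i$ are the projections on these two summands. On each of them the hermitian form has the signature of $h$ at $\sigma$. So both $L_i$ have index $1$.

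The $v$-adic Tate module of $B_y$ is $\cO_vu\oplus\cO_v\bar u$, the sum of the two eigenlines of $E$. They are isotropic and perfectly paired, since $\deg\lambda$ is prime to $p$. The $\varepsilon_i$ split $(M_v\oplus\kappa M_v^*)\otimes(\cO_vu\oplus\cO_v\bar u)$ into $M_vu\oplus\kappa M_v^*\bar u$ and $M_v\bar u\oplus\kappa M_v^*u$. This gives (2).
\end{prv}

We need the action on $H^1(A_i,L_i)$ to be trivial. The point of the next lemma is that this can be achieved without shrinking $P$.

\begin{lem}\label{level}
There is a subgroup $\Delta$ such that $\Delta_P$ acts trivially on $H^1(A_i,L_i)$ for $i=1,2$.
\end{lem}
\begin{prv}
These modules are torsion free, so we may work over $\C$. Drop the index $i$ and let $\psi$ be the Riemann form. Since $q(\Lambda_F)\subset2\cO_F$, the bundle is the square of a symmetric one. So $\psi$ is even on $\Omega$ and the Appell--Humbert semicharacter is trivial.

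Consider the Heisenberg group $\Omega_\Q\times\C^*$, with cocycle $\exp(\pi\sqrt{-1}\,\psi)$. It acts on the space $\mathcal H$ of entire functions on $\Omega_\R$ by the Appell--Humbert formulas, and $H^1(A,L)=H^1(\Omega,\mathcal H)$ \cite[\S2]{Mum}. The group $G(F)$ acts on $\mathcal H$ by substitution, normalizing this action. On the stabilizer of $\Omega$ this is the canonical linearization, since it is trivial on the fibre at $0$.

Let $\omega$ be the direct limit of $H^1(\Omega',\mathcal H)$ over the finite index sublattices $\Omega'\subset\Omega$. Both groups act on $\omega$, and $\Omega'$ acts trivially on $H^1(\Omega',\mathcal H)$. So $\omega$ is a smooth representation of the Heisenberg group of $\Omega\otimes\A_f$, and $H^1(A,L)$ is its space of $\Omega\otimes\hat\Z$-invariants.

By the Stone--von Neumann theorem \cite[Ch. 2]{MVW} for $X_v\oplus X_v^*$, we have $\omega=\mathcal S(X_v)\otimes\omega'$. Here $\mathcal S(X_v)$ is the space of locally constant functions with compact support, on which $X_v$ acts by translations and $X_v^*$ by characters. The action of $SL(X_v)$ on $\mathcal S(X_v)$ by substitution normalizes this Heisenberg group in the same way as $G(F)$ does. Hence $\gamma\in G(F)$ acts on $\omega$ as the tensor product of its substitution action with an operator on $\omega'$, and these operators form a representation of $G(F)$. By Lemma \ref{split} (2),
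$$H^1(A,L)=\C[\kappa^{-1}M_v/M_v]\otimes Y,$$
where $Y\subset\omega'$ is the space of invariants under the completion of $\Omega$ away from $v$.

The space $Y$ is an irreducible representation of the prime-to-$v$ part of the theta group of $L$. The group $\Delta_0$ acts on $Y$ and normalizes that part. By Lemma \ref{finite}, a finite index subgroup $\Delta$ acts trivially on $Y$. Finally $P$ acts trivially on $\kappa^{-1}M_v/M_v$.
\end{prv}

\begin{coro}\label{cm}
For every $y\in\Sigma$ there is a subgroup $\Delta$ such that $\Delta_P$ acts trivially on $H^2(\cA_y,L)$ and $\theta$ maps this module into $\Dec(\Delta_P)\otimes W$.
\end{coro}
\begin{prv}
The isogeny of Lemma \ref{split} embeds $H^2(\cA_y,L)$ equivariantly in $H^1(A_1,L_1)\otimes H^1(A_2,L_2)$. Apply Lemma \ref{level}, ($\theta1$) and ($\theta2$).
\end{prv}

\subsection{Specialization to the supersingular point}

\begin{prop}\label{spread}
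There is a subgroup $\Delta$ such that $\Delta_P$ acts trivially on $H^2(\cA_z,L)$ and $\theta$ maps this module into $\Dec(\Delta_P)\otimes R$.
\end{prop}
\begin{prv}
Let $\Delta'$ be given by Corollary \ref{cm} for one point $y_0\in\Sigma$, and put $\Gamma=\Delta'_P$. The arithmetic group $O(\Lambda_F,q)$ has real rank $2$, so it acts on $H^2(\cA,L)$ through a finite group by Lemma \ref{finite}. The character of this action is constant on the connected scheme $S[1/p]$. As $\Gamma$ acts trivially at $y_0$, it acts trivially on $H^2(\cA,L)$.

Let $\mathcal C\subset H^2(\Gamma,\Z_p)$ be the set of classes whose restriction to $\Delta_P$ lies in $\Dec(\Delta_P)$ for some $\Delta<\Delta'$. It is a submodule, so it is finitely generated, and a single $\Delta$ works for all its elements. We fix such a $\Delta$.

Let $\eta\in H^2(\cA,L)$, and let $\phi$ be the image of $\theta(\eta)$ in
$$\bigl(H^2(\Gamma,\Z_p)/\mathcal C\bigr)\otimes_{\Z_p}\cO(S).$$
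By ($\theta1$), Corollary \ref{cm} and the flatness of $W$, we have $\phi(y)=0$ for all $y\in\Sigma$.

The module above is a direct sum of copies of $\cO(S)$ and of quotients $\cO(S)/p^a$. Suppose $g\in\cO(S)$ takes values in $p^aW$ on $\Sigma$, with $a\ge1$. Then $g$ vanishes on a dense subset of the special fibre, which is reduced. So $g$ is divisible by $p$, and by induction it is divisible by $p^a$. Since moreover $\bigcap_ap^a\cO(S)=0$, we conclude that $\phi=0$.

Thus $\theta(\eta)\in\mathcal C\otimes\cO(S)$. The specializations of the classes $\eta$ at $z$ generate $H^2(\cA_z,L)$ over $R$, and the proposition follows from ($\theta1$).
\end{prv}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{key}}

Take $\Delta$ from Proposition \ref{spread}. Pull-back by the isogeny (\ref{iso}) is injective and $\Delta_P$-equivariant, so $\Delta_P$ maps into $\Gamma_*$. Let $\xi$ be as in Proposition \ref{torsion}. By ($\theta1$),
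$$\sum_i\beta(\chi_i|_{\Delta_P})\otimes c_i=\theta(f^*\xi)\in\Dec(\Delta_P)\otimes R.$$
Put $T=H^2(\Delta_P,\Z_p)/\Dec(\Delta_P)$. The left hand side defines an element of $T[p]\otimes_{\F_p}R/p$, and this group injects into $T\otimes R$ by flatness. So that element is zero. The $c_i$ being independent, $\beta(\chi_1|_{\Delta_P})\in\Dec(\Delta_P)$.

By Lemma \ref{dense}, the closure of $\Delta_P$ in $G(\A_{F,f})$ is open and contains $P$. It maps into $K_*$, so $\chi_1$ is a continuous character of it. Let $\chi$ be its restriction to $P$. Then $\chi(t)\neq0$. The character $\chi_1$ vanishes on an open subgroup of the adelic group away from $v$. After imposing this congruence condition on $\Delta$, we have $\chi_1=\chi$ on $\Delta_P$. $\Box$

\subsection{Translates of the character}

Let $\varpi$ be a uniformizer of $F_v$ and $P_s<SL_m(\cO_v)$ the principal congruence subgroup of level $\varpi^s$. Then $P=P_e$, where $e$ is the valuation of $\kappa$. Choose $a\ge e$ such that $\chi$ vanishes on $P_a$.

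\begin{lem}\label{translate}
Let $s\ge2a+3$ and $\gamma\in P_s$. Suppose that $\chi(g\gamma g^{-1})=0$ for every $g\in SL_m(F_v)$ such that $gP_sg^{-1}\subset P$. Then $\gamma\in P_{s+1}$.
\end{lem}
\begin{prv}
Write $s-e=\alpha+\alpha'$ with $|\alpha-\alpha'|\le1$. For $u\in\cO_v^*$ put
$$d=\mathrm{diag}(u\varpi^{-\alpha},\varpi^{\alpha'},u^{-1}\varpi^{\alpha-\alpha'},1,\dots,1).$$
Let $\gamma'\in P_s$. All entries of $d\gamma'd^{-1}-1$, except the one in position $(1,2)$, have valuation at least $s-\max(\alpha,\alpha')-1\ge a$. Hence
$$d\gamma'd^{-1}\in x_{12}(u\varpi^{e-s}\gamma'_{12})P_a\subset P.$$
So the hypothesis applies to $g=dk$ for every $k\in SL_m(\cO_v)$. Take $\gamma'=k\gamma k^{-1}$. If $\gamma'_{12}$ had valuation exactly $s$, we could choose $u$ with $u\varpi^{e-s}\gamma'_{12}=\kappa$, and we would get $\chi(t)=0$.

Therefore every conjugate under $SL_m(\cO_v/\varpi)$ of the matrix $\varpi^{-s}(\gamma-1)\bmod\varpi$ has a zero in position $(1,2)$. Such a matrix is scalar. Its trace is zero and $p\nmid m$, so it vanishes.
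\end{prv}

\subsection{Proof of Theorem \ref{main}}

Take $\Delta$ and $\chi$ from Theorem \ref{key}. Let $s_0=2a+3$ and $\Gamma=\Delta\cap P_{s_0}$, an arithmetic subgroup of $G(F)$. We prove by induction that
$$\Gamma^{(2j)}\subset P_{s_0+j}\quad\text{for all } j\ge0 .$$
This gives $RS$ for $\Gamma$, and the theorem follows by commensurability.

Assume $\Gamma^{(2j)}\subset P_s$ with $s=s_0+j$, and let $\gamma\in\Gamma^{(2j+2)}$. If $\delta\in\Delta$ satisfies $\delta P_s\delta^{-1}\subset P$, then $\delta\Gamma^{(2j)}\delta^{-1}\subset\Delta_P$. Hence $\delta\gamma\delta^{-1}\in\Delta_P^{(2)}$, and $\chi(\delta\gamma\delta^{-1})=0$ by Lemma \ref{detect}.

The set of $g\in SL_m(F_v)$ with $gP_sg^{-1}\subset P$ is open, and $g\mapsto\chi(g\gamma g^{-1})$ is locally constant on it. As $\Delta$ is dense in $SL_m(F_v)$ by Lemma \ref{dense}, this function is zero. Lemma \ref{translate} gives $\gamma\in P_{s+1}$. $\Box$

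\subsection{Proof of Theorem \ref{real}}

Let $(Y,b)$ be the skew-hermitian space over $D$ defining the lattice. Its unitary group is $O(n,1)$ at one real place of $F$ and is compact at the others. Let $p\in\{2,3\}$ be such that $D$ is unramified above $p$. By weak approximation there is a totally imaginary quadratic extension $E=F(\delta)$, with $\bar\delta=-\delta$, in which the primes above $p$ split and the primes where $D$ ramifies do not. Then $E$ satisfies $(*)$ and embeds in $D$.

Write $D=E\oplus\mathbf jE$, where $\mathbf j$ anticommutes with $\delta$, and let $\pi:D\to E$ be the projection. Then $h=\delta\,\pi\circ b$ is a non degenerate hermitian form on $Y$, viewed as an $E$-vector space of dimension $n+1$. It is invariant under $U(Y,b)$.

At a real place $\sigma$ the algebra $D$ splits. So $Y\otimes_{F,\sigma}\R=Y_\sigma\otimes_\R\C$, where $Y_\sigma$ is a real quadratic space and $U(Y,b)$ acts as $O(Y_\sigma)$. This representation is irreducible, so $h$ is a real multiple of the hermitian extension of the form of $Y_\sigma$. After multiplying $h$ by an element of $F$ with suitable signs, it has signature $(n,1)$ at one place and is positive definite at the others.

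The identity component of $U(Y,b)$ is semisimple, so it is an $F$-subgroup of $SU(Y,h)$. Hence the given lattice virtually embeds in a lattice of the simplest type over $E$, and Theorem \ref{main} applies. $\Box$

\section{Concluding remarks}

The two halves of $(*)$ play different roles. The primes $2$ and $3$ appear because they are the ones dividing the order of an automorphism of an elliptic curve, which Proposition \ref{torsion} needs. The splitting condition makes the points with multiplication by $E$ ordinary. Without it their Hecke orbit is not dense modulo $p$, and the proof of Proposition \ref{spread} breaks down. For instance our theorem does not cover $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$.

\begin{ques}
Is every lattice of the simplest type in $SU(n,1)$ virtually left-orderable?
\end{ques}

The proof gives no bound on the index of the subgroup in Theorem \ref{main}, and we have not shown that it can be taken to be a congruence subgroup.

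\end{document}
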